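\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\numberwithin{equation}{section}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\End{End}
\DeclareMathOperator\Spec{Spec}
\DeclareMathOperator\Spf{Spf}
\DeclareMathOperator\Fil{Fil}
\DeclareMathOperator\wt{wt}
\DeclareMathOperator\Lie{Lie}
\DeclareMathOperator\Ad{Ad}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\lieg}{\mathfrak g}\newcommand{\lieb}{\mathfrak b}
\newcommand{\liet}{\mathfrak t}\newcommand{\liel}{\mathfrak l}
\newcommand{\mm}{\mathfrak m}\newcommand{\pp}{\mathfrak p}\newcommand{\af}{\mathfrak a}
\newcommand{\cA}{\mathcal A}\newcommand{\cB}{\mathcal B}\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}\newcommand{\cM}{\mathcal M}\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}\newcommand{\cQ}{\mathcal Q}\newcommand{\cR}{\mathcal R}
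\newcommand{\cT}{\mathcal T}\newcommand{\cW}{\mathcal W}\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}\newcommand{\fX}{\mathfrak X}
\newcommand{\Ot}{\widetilde{\mathcal O}}\newcommand{\Wb}{\overline W}
\newcommand{\rhobar}{\overline\rho}
\newcommand{\dR}{\mathrm{dR}}\newcommand{\tri}{\mathrm{tri}}
\newcommand{\an}{\mathrm{an}}\newcommand{\reg}{\mathrm{reg}}\newcommand{\sss}{\mathrm{ss}}
\newcommand{\BdR}{\mathrm B_{\mathrm{dR}}}
\newtheorem{theo}{Theorem}[subsection]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}
\newtheorem{theo0}{Theorem}[section]

\title{Companion forms of arbitrary weight and their multiplicities}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Under the Taylor--Wiles assumptions, we determine the companion points of every generic point of a definite unitary eigenvariety. We also compute the dimensions of the corresponding spaces of overconvergent eigenforms and the multiplicities of the companion constituents. The Galois representation need not be de Rham, and its Sen weights need be neither integral nor distinct. These results follow from a description of the patching functor on category $\cO$ by a local model of the trianguline variety, which we construct in arbitrary weight.
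\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Fix a prime $p>2$ and an integer $n\geq2$. This paper is about companion forms on definite unitary groups in $n$ variables, that is, overconvergent eigenforms of finite slope which share a Galois representation but have different weights. Breuil, Hellmann and Schraen \cite{BHS} found their weights when the Galois representation is generic and crystalline above $p$, with distinct Hodge--Tate weights. We remove all these conditions except genericity, and we count the forms. In particular our weights are arbitrary $p$-adic numbers.

The setting is that of \cite[\S5.1]{BHS}. Let $F/F^+$ be a CM extension in which the places $\pp\mid p$ split, and $\mathbb G$ a definite unitary group over $F^+$ which becomes $\GL_n$ over $F$. Fix a tame level $U^p$, a finite set $\Sigma$ of split places containing those above $p$ and those at which $U^p$ is not maximal, and an automorphic residual representation $\rhobar$. We assume throughout:
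\begin{enumerate}
\item[(a)] $F/F^+$ is unramified, $\zeta_p\notin F$, and $\mathbb G$ is quasi-split at all finite places;
\item[(b)] $U^p$ is small enough in the sense of \cite[\S5.1]{BHS}, and hyperspecial at the inert places;
\item[(c)] $\rhobar$ is absolutely irreducible and $\rhobar(\cG_{F(\zeta_p)})$ is adequate.
\end{enumerate}
Let $L/\Q_p$ be a large finite extension. The group $G_p=\prod_{\pp\mid p}\GL_n(F^+_\pp)$, with its Borel subgroup $B_p=T_pN_p$, acts on the space $\Pi$ of locally analytic vectors in the completed cohomology localized at $\rhobar$. A point of the eigenvariety $Y(U^p,\rhobar)$ is a pair $x=(\rho,\delta)$ for which the space of overconvergent eigenforms
\[S^\dagger(x):=\Hom_{T_p}\big(\delta,J_{B_p}(\Pi[\mm_\rho])\big)\]
is nonzero. A \emph{companion point} of $x$ is a point $(\rho,\delta')$ of $Y(U^p,\rhobar)$ with $\delta'\delta^{-1}$ algebraic. Let $(\delta^\natural_{\pp,i})=\iota^{-1}(\delta)$ be the Galois normalization of $\delta$ from \cite[\S5.1]{BHS}. We call $x$ \emph{generic} if, for all $\pp$ and $i\neq j$, the character $\delta^\natural_{\pp,i}/\delta^\natural_{\pp,j}$ is neither algebraic nor the product of an algebraic character and the cyclotomic character $\varepsilon$.

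Let $x$ be generic and $L$-rational, and let $\mu$ be the derivative of $\delta$. The roots $\beta$ with $\langle\mu+\varrho,\beta^\vee\rangle\in\Z$ are those of a product $G$ of general linear groups, with Borel subgroup $B$ and Weyl group $W$. Let $\lambda$ be the antidominant element of $W\cdot\mu$, and $P\supset B$ the parabolic subgroup whose Weyl group $W_P$ is the stabilizer of $\lambda$. For $w\in\Wb:=W/W_P$ put
\[\lambda_w:=w\cdot\lambda,\qquad\delta_w:=\delta z^{\lambda_w-\mu},\qquad x_w:=(\rho,\delta_w).\]
Consider the scheme
\[X:=\{(F_\bullet,F'_\bullet,\psi)\in G/B\times G/P\times\Lie G\ :\ \psi\text{ preserves }F_\bullet\text{ and }F'_\bullet\}.\]
Let $V_w\subset X$ be the locus where the two flags have relative position $w$, let $X_w$ be its closure, and put $\partial X_w:=X_w\setminus V_w$. The eigenvalues of $\psi$ along $F_\bullet$ give a map $\kappa$ from $X$ to the Cartan subalgebra $\liet$. We attach to $x$ a point $x_\dR\in\kappa^{-1}(0)$, made of the triangulation, the Hodge filtration and Fontaine's nilpotent operator. Define $w_x\in\Wb$ by $x_\dR\in V_{w_x}$.

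Finally, let $S^\dagger(L(\lambda_w))\subset S^\dagger(x_w)$ be the space of eigenforms which generate a quotient of the simple highest weight module $L(\lambda_w)$. When $\mu$ is integral, this space is $\Hom_{G_p}(\Pi_w,\Pi[\mm_\rho])$, where $\Pi_w$ is the companion constituent attached to $\delta_w$ by the construction of Orlik and Strauch \cite[Lem.~5.2.2]{BHS}.

\begin{theo0}\label{A}
Let $x\in Y(U^p,\rhobar)$ be any generic point, and put $m:=\dim S^\dagger(x_{w_x})$.
\begin{enumerate}
\item[(i)] The companion points of $x$ are exactly the $x_w$ with $w\succeq w_x$. In particular $m\geq1$.
\item[(ii)] For $w\succeq w_x$, the scheme $X_w$ is Cohen--Macaulay at $x_\dR$, and $\dim S^\dagger(x_w)$ is $m$ times its Cohen--Macaulay type at $x_\dR$.
\item[(iii)] For $w\succeq w_x$, $\dim S^\dagger(L(\lambda_w))$ is $m$ times the minimal number of generators at $x_\dR$ of the image of the radical ideal of $\partial X_w$ in the structure sheaf of the fibre $X_w\times_\liet\{0\}$.
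\end{enumerate}
\end{theo0}

\begin{theo0}\label{B}
Let $x=(\rho,\delta)\in Y(U^p,\rhobar)$ be generic. Assume that $\rho$ is a smooth point of the framed deformation spaces at the places of $\Sigma$ prime to $p$. Then $Y(U^p,\rhobar)$ is Cohen--Macaulay and flat over the weight space at $x$. Moreover the coherent sheaf $J_{B_p}(\Pi)^\vee$ is isomorphic at $x$ to the sum of $m$ copies of the dualizing sheaf.
\end{theo0}

Statements like (i) were conjectured by Breuil \cite{Br} for crystabelline points and by Hansen \cite{Ha} in arbitrary weight. For generic crystalline points, (i) and the nonvanishing in (iii) are proved in \cite[Th.~5.3.3]{BHS} when the weights are regular, and by Wu \cite{Wu} when they are not. See also Ding \cite{Di} for $n=2$, and He \cite{He} for certain semistable points. The local analogue of (i), on the trianguline variety, is treated by Qian \cite{Qi}. Multiplicities were computed by Hellmann, Hernandez and Schraen \cite{HHS} at generic crystalline points of regular weight when $n=3$. They identify the patching functor with a multiple of a functor of Bezrukavnikov \cite{Be}, and they expect this for all $n$, in line with \cite{EGH}. The Cohen--Macaulay and flatness statements of Theorem \ref{B} are in \cite[Th.~5.4.2]{BHS} for generic crystalline strictly dominant points.

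Both theorems follow from Theorem \ref{main}, which computes the patching functor at every generic point. Its proof has three steps.

The first is a rigidity theorem (\S\ref{geom}). Consider an exact functor from the deformed category $\cO$ to modules over a local ring of $X$, with the expected depth and support. If all Verma modules are sent to modules of the same rank, the functor is a multiple of an explicit one. The reason is that $\partial X_w$ is cut out by one equation, while $X_w$ is regular in codimension two.

The second step (\S\ref{local}) extends the local model of \cite{BHS} and \cite{Wu} to nonintegral weights.

The third step (\S\ref{patch}) is the equality of ranks, which contains the existence of the companion points. We show that a drop of rank would produce a certain divisor on the patched eigenvariety, lying over a hyperplane $\langle\wt+\varrho,\beta^\vee\rangle=k$. If $\beta$ is simple, classical points are dense in this divisor, and this rules it out. The idea comes from the work of Ding and Wu on partially classical families \cite{Di}, \cite[Th.~1.5]{Wu}. If $\beta$ is not simple, the hyperplane has in general no dominant weight, so classical points are not available. We then follow the divisor to a point of integral weight, where the simple roots already force all ranks to agree.

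We do not treat nongeneric points, and we do not compare different triangulations of the same $\rho$.

\medskip
\noindent\textbf{Notation.} We write $\lieg\supset\lieb\supset\liet$ for the $\Q_p$-Lie algebras of $G_p,B_p,T_p$ tensored with $L$, and $\varrho$ for half the sum of the positive roots. We identify $\liet^*$ with $\liet$ by the trace form. The algebraic character of weight $\nu$ is $z^\nu$. We enlarge $L$ whenever we need a point to be rational. The abbreviation MCM stands for maximal Cohen--Macaulay, and allows the zero module. Numbers in \cite{BHS} refer to the first arXiv version.

\section{Sheaves on schemes related to the Springer resolution}\label{geom}

We study the divisors and the singularities of the $X_w$. We then prove the rigidity theorem for exact functors from category $\cO$ to sheaves on $X$.

\subsection{Preliminaries}

Let $G$ be a product of general linear groups over $L$, with Lie algebra $\liel$ and standard subgroups $B\subset P$. Define $X$, $V_w$, $X_w$ and $\kappa$ as in the introduction. The characteristic polynomials of $\psi$ on the graded pieces of $F'_\bullet$ give $\kappa':X\to\liet/W_P$. The scheme $\cT:=\liet\times_{\liet/W}\liet/W_P$ is a reduced complete intersection. Its components are the $\cT_w=\{(t,w^{-1}t)\}\simeq\liet$ for $w\in\Wb$. We regard a root $\beta$ as a function on $X$ through $\kappa$. We use the following facts from \cite[\S2]{BHS} and \cite[\S2]{Wu}.

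\begin{enumerate}
\item[(X1)] $X$ is a reduced local complete intersection of pure dimension $\dim G$, with irreducible components $X_w$. We have $X_w\subset\bigcup_{v\preceq w}V_v$, and $(\kappa,\kappa')$ maps $X_w$ onto $\cT_w$.
\item[(X2)] $V_w=G\times^{B\cap wPw^{-1}}\Lie(B\cap wPw^{-1})$ is smooth over $\liet$, with irreducible fibres.
\item[(X3)] The completed local ring of $X_w$ at a closed point with $\psi$ nilpotent is a domain.
\end{enumerate}
By (X2), a point of codimension $c$ in $X_w$ maps to a point of codimension at most $c$ in $\liet$.

The stable flags of a cyclic endomorphism correspond to the factorizations of its characteristic polynomial. Hence the locus where $\psi$ is regular is $X^\reg=\liel^\reg\times_{\liet/W}\cT$. So $X_w^\reg\simeq\liel^\reg\times_{\liet/W}\liet$ is smooth over $\liet$ with irreducible fibres. For a positive root $\beta$, let $D_{w,\beta}$ be the closure of $X_w^\reg\cap\{\beta=0\}$. It is an irreducible divisor of $X_w$, and $\beta$ is a uniformizer at its generic point. It is the only component of $X_w\cap\{\beta=0\}$ on which $\psi$ is generically regular, and $D_{w,\beta}=D_{s_\beta w,\beta}$.

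\subsection{Divisors and singularities}

We describe the boundary of $X_w$ and bound its singular locus.

\begin{lem}\label{boundary}
(i) The set $\partial X_w$ is locally the zero set of one function. It is the union of the $D_{w,\beta}$ with $s_\beta w\prec w$.

(ii) If $v=s_\beta w\prec w$, then $X_v\cap\{\beta=0\}=D_{w,\beta}$ as sets.

(iii) A point of $V_u\cap\kappa^{-1}(0)$ lies in $X_w$ if and only if $w\succeq u$.
\end{lem}

\begin{proof}
Let $v=s_\beta w\prec w$. Then $\beta$ is a root of $B\cap vPv^{-1}$, so the irreducible set $V_v\cap\{\beta=0\}$ contains points with $\psi$ regular. Its closure is therefore $D_{v,\beta}=D_{w,\beta}$, which thus lies in $\partial X_w$.

The boundary of a Schubert cell in its closure is the zero set of a Pl\"ucker coordinate. This gives the first claim of (i), and shows that $\partial X_w$ has pure codimension one. Let $C$ be one of its components, with generic point in $V_v$, $v\prec w$. By (X1), $\kappa(C)$ is fixed by an element of $wW_Pv^{-1}$. Since $\kappa(C)$ has codimension at most one, this element is a reflection $s_\beta$. Hence $v=s_\beta w$ and $C=D_{w,\beta}$.

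In (ii), a component of $X_v\cap\{\beta=0\}$ which misses $V_v$ would be some $D_{v,\gamma}$ with $s_\gamma v\prec v$. Its image under $\kappa$ forces $\gamma=\beta$, which is absurd. By (ii), $X_v\cap\kappa^{-1}(0)\subset X_{s_\beta v}$ whenever $v\prec s_\beta v$. These relations generate the Bruhat order, so (iii) follows from (X1).
\end{proof}

\begin{prop}\label{R2}
The singular locus of $X_w$ has codimension at least three.
\end{prop}

\begin{proof}
We may assume the base field algebraically closed. Near a closed point, the decomposition into generalized eigenspaces of $\psi$ extends \'etale locally, and every stable flag splits along it. So, up to smooth morphisms, $X$ is locally a product of schemes of the same kind for the groups $\GL_{n_i}$, where the $n_i$ are the dimensions of these eigenspaces. The scheme $X_w$ corresponds to a single component of this product, because every component is birational to the space of pairs $(F_\bullet,\psi)$. Outside a subset of codimension three we have $\sum(n_i-1)\leq2$. It is thus enough to prove smoothness for $\GL_2$, and the proposition for $\GL_3$.

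If $P=G$, then $X$ is a vector bundle over $G/B$. For $\GL_2$ and $P=B$, one component is a vector bundle over $\mathbb P^1$. The other is the vector bundle over $\mathbb P^1\times\mathbb P^1$ defined by asking that $\psi-\kappa_2$ kill $F'_1$ and have image in $F_1$.

Let $G=\GL_3$ and $P=B$. The singular locus is closed and stable under scaling $\psi$. By \cite[Prop.~2.5.3(ii)]{BHS}, $X_w$ is smooth at a point of $V_v$ with $\psi=0$ if the Schubert variety is smooth there and $\liet^{wv^{-1}}$ has codimension $\ell(w)-\ell(v)$. For $\GL_3$ this fails only for $(w,v)=(w_0,1)$. So at a singular point $F_\bullet=F'_\bullet$. Moreover $\psi$ is not regular, and it has a single eigenvalue by the case of $\GL_2$. These points form a set of dimension $6$, whereas $\dim X_w=9$.

Finally let $P$ be maximal in $\GL_3$. By duality we may assume that $F'_\bullet$ is a line $[l_1:l_2:l_3]$. Fix $F_\bullet$ to be standard, and let $t_i=\psi_{ii}$. The $i$-th component lies in the locus where the line is in $F_i$ and has eigenvalue $t_i$. This locus has the same dimension as the component, and it is smooth for $i=1,2$. For $i=3$ its equations are
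\[(t_1-t_3)l_1+\psi_{12}l_2+\psi_{13}l_3=0,\qquad(t_2-t_3)l_2+\psi_{23}l_3=0.\]
Their differentials are independent unless $l_2=l_3=t_2-t_3=\psi_{23}=0$, a condition of codimension three.
\end{proof}

\subsection{The deformed category $\cO$}

We recall Soergel's theory and define the functor $\cB$.

Let $\lambda\in\liet^*$ be antidominant, and attach $G$, $P$ and the $\lambda_w$ to it as in the introduction. For a positive root $\beta$ of $G$, we have $s_\beta w\prec w$ if and only if $\langle\lambda_w+\varrho,\beta^\vee\rangle>0$. Let $S$ be the completed local ring of $\liet^*$ at $0$, so that $\liet\subset S$, and let $Q$ be its fraction field.

Let $\Ot$ be the deformation over $S$ of the block $\cO_\lambda$ of $\lambda$. Its objects are finitely generated $U(\lieg)\otimes S$-modules $E=\bigoplus_\nu E_\nu$. Here $\nu-\lambda$ runs through the root lattice, and $h\in\liet$ acts on $E_\nu$ by $\nu(h)+h\in S$. Write $\Delta_w$ for the deformed Verma module of highest weight $\lambda_w$, $\nabla_w$ for its dual, and $\Xi$ for the projective cover of $L(\lambda)$. The following holds for every $\lambda$, integral and regular or not \cite{So}, \cite{Fi1}, \cite{Fi2}.

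\begin{enumerate}
\item[(O1)] $\Ot$ is the category of finite modules over a finite free $S$-algebra $\cA$, and $\cO_\lambda$ is that of finite modules over $\cA/\mm_S\cA$. Projective objects have Verma flags. Over $Q$ the category is semisimple, with simple objects $\Delta_w\otimes Q\simeq\nabla_w\otimes Q$.
\item[(O2)] $\Xi$ is self-dual, and has a filtration whose graded pieces are the $\nabla_w$, each occurring once. The $S$-module $\Hom(\Xi,\nabla_w)$ is generated by a surjection $\pi_w$.
\item[(O3)] $Z:=\End(\Xi)$ is the completed local ring of $\cT$ at $0$. It acts on the summand $\Delta_w\otimes Q$ of $\Xi\otimes Q$ by restriction to $\cT_w$. The functor $\mathbb V=\Hom(\Xi,-)$ to $Z$-modules is fully faithful on projective objects.
\end{enumerate}

\begin{lem}\label{shap}
(i) If $v=s_\beta w\prec w$, there are an injection $\Delta_v/\beta\to\Delta_w/\beta$ and a surjection $\nabla_w\to\nabla_v/\beta$. The latter can be chosen to carry $\pi_w$ to $\pi_v$ modulo $\beta$.

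(ii) The sequence $0\to\Delta_w\to\nabla_w\to\bigoplus_{s_\beta w\prec w}\nabla_{s_\beta w}/\beta$ is exact.
\end{lem}

\begin{proof}
Put $k=\langle\lambda_w+\varrho,\beta^\vee\rangle$. The Shapovalov element $\theta_{\beta,k}$ gives a nonzero singular vector in every Verma module whose highest weight lies on the hyperplane $\langle\cdot+\varrho,\beta^\vee\rangle=k$ \cite[\S4.12]{Hu}. It thus defines a map $\Delta_v/\beta\to\Delta_w/\beta$ which is injective modulo $\mm_S$. This map is split injective over $S/\beta$ on each weight space, so its dual is surjective. By (O2) the image of $\pi_w$ is a unit times $\pi_v$, and we rescale.

In (ii), the composite is zero because $\lambda_w$ is not a weight of the last term. As the weight spaces of $\Delta_w$ are free, it is enough to check exactness at the primes of height one of $S$. By Shapovalov's formula \cite[\S5.8]{Hu}, the determinant of $\Delta_w\to\nabla_w$ in weight $\nu$ is a unit times $\prod_{s_\beta w\prec w}\beta^{\operatorname{rk}(\nabla_{s_\beta w})_\nu}$. Together with the surjectivity in (i), this gives exactness by comparing lengths.
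\end{proof}

For a noetherian $Z$-algebra $R$, let $\cB_R$ be the right exact functor on $\Ot$ given on projective objects by
\[\cB_R(E):=\Hom_Z\big(\Hom(E,\Xi),R\big).\]
It commutes with flat base change in $R$, and $\cB_R(\Xi)=R$.

\begin{lem}\label{determined}
Let $R'$ be an $R$-algebra and $\cM$ an exact functor from $\Ot$ to $R'$-modules. Assume that $\cN:=\cM(\Xi)$ is flat over $R$, and that $Z$ acts on it through $R$. Then $\cM\simeq\cB_R\otimes_R\cN$.
\end{lem}

\begin{proof}
Let $E$ be projective, and choose a presentation $Z^b\to Z^a\to\Hom(E,\Xi)\to0$. By (O3), $\Hom(E,\Xi)=\Hom_Z(\mathbb VE,Z)$. The module $\mathbb VE$ is $S$-free, hence reflexive over the Gorenstein ring $Z$. So $0\to\mathbb VE\to Z^a\to Z^b$ is exact. Apply $\Hom_Z(\mathbb VE',-)$ for $E'$ projective and use (O3) again. It follows that $0\to E\to\Xi^a\to\Xi^b$ is exact. Therefore the natural map $\cM(E)\to\Hom_Z(\Hom(E,\Xi),\cN)=\cB_R(E)\otimes_R\cN$ is bijective. Both functors are right exact, so the lemma follows.
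\end{proof}

For $\lambda$ regular and integral, Bezrukavnikov's functor used in \cite{HHS} is exact and sends $\Xi$ to the structure sheaf. The lemma thus identifies its completions with $\cB$. We shall not use this.

\subsection{A rigidity theorem}

Fix $x\in V_u(L)$ with $\kappa(x)=0$, and put $R=\widehat\cO_{X,x}[[z_1,\dots,z_e]]$. This is a reduced Gorenstein ring, of dimension $d$ say. It is a $Z$-algebra through $(\kappa,\kappa')$ and an $S$-algebra through $\kappa$. Let $\cY_w=\Spec R_w$ be the inverse image of $X_w$ in $\Spec R$. By Lemma \ref{boundary} and (X3), $R_w$ is a domain if $w\succeq u$, and is zero otherwise. Let $J_w\subset R_w$ be the radical ideal of the inverse image $\partial\cY_w$ of $\partial X_w$.

\begin{theo}\label{rigid}
Let $\cM$ be an exact $S$-linear functor from $\Ot$ to finite $R$-modules. Assume that:
\begin{enumerate}
\item[(a)] $\cM(E)$ is MCM whenever $E$ is $S$-free;
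\item[(b)] each $\cM(\Delta_w)$ is an $R_w$-module, and for $w\succeq u$ its rank is an integer $r\geq1$ independent of $w$.
\end{enumerate}
Then $\cM(\Xi)$ is free of rank $r$, and $Z$ acts on it through $R$. Moreover the $R_w$ are normal and Cohen--Macaulay, $\cB_R$ is exact, and
\[\cB_R(\nabla_w)\simeq R_w,\qquad\cB_R(\Delta_w)\simeq J_w\simeq\omega_{R_w},\qquad\cB_R(L(\lambda_w))\simeq J_w\cdot(R_w/\mm_SR_w).\]
\end{theo}

\begin{proof}
Put $\cN=\cM(\Xi)$ and $\cN_w=\cM(\nabla_w)$. By exactness these modules have no $S$-torsion. After tensoring with $Q$ they become $\bigoplus_v\cM(\Delta_v)\otimes Q$ and $\cM(\Delta_w)\otimes Q$. So $\cN_w$ is an $R_w$-module, of rank $r$ if $w\succeq u$. By (X1) and (O3), $Z$ acts on $\cN$ through $R$.

The ring $R_u$ is regular, so $\cN_u$ is free. Lift a basis along the surjection $\cN\to\cN_u$. This gives $f:R^r\to\cN$. Composing with $\cM(\pi_w)$ gives maps $f_w:R_w^r\to\cN_w$.

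\smallskip\noindent\textbf{Step 1.} \emph{The map $f_w$ is bijective over the regular locus $U_w$ of $\cY_w$.}

We use induction on $w\succeq u$, the case $w=u$ being clear. Let $w\succ u$. By (a), $\cN_w$ is locally free of rank $r$ on $U_w$. If the claim fails, $\det f_w$ vanishes on $C\cap U_w$ for some irreducible closed subset $C\subset\cY_w$ of codimension one. By Lemma \ref{boundary}(i), $\partial\cY_w$ is the zero set of an element of the maximal ideal of $R_w$. Hence $C\cap\partial\cY_w$ contains a point $\eta$ of codimension at most two.

This point lies over some $D_{w,\beta}$ with $v=s_\beta w\prec w$. So $\eta\in\cY_v$ and $\beta(\eta)=0$. By Proposition \ref{R2}, $\eta$ belongs to both $U_w$ and $U_v$. Lemma \ref{shap}(i) gives a factorization of $f_v\otimes k(\eta)$ as
\[k(\eta)^r\xrightarrow{\ f_w\ }\cN_w\otimes k(\eta)\longrightarrow\cN_v\otimes k(\eta).\]
The composite is bijective by induction, and the middle term has dimension $r$. So $\det f_w$ does not vanish at $\eta$, a contradiction.

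\smallskip\noindent\textbf{Step 2.} \emph{The map $f$ is bijective.}

It is injective, since $R$ is reduced and $f$ is bijective at the generic points. Let $(\Xi_i)$ be the filtration in (O2), with $\Xi_i/\Xi_{i-1}=\nabla_{w_i}$. Lift $\pi_{w_i}$ to a map $\Xi\to\Xi_i$, and view it as an element $\zeta_i\in Z$. As $\zeta_i$ acts on $\cN$ through $R$, the module $\zeta_if(R^r)$ lies in $f(R^r)\cap\cM(\Xi_i)$. Its image in $\cN_{w_i}$ is the image of $f_{w_i}$. By Step 1 and induction on $i$, $f$ is surjective outside $\bigcup_w(\cY_w\setminus U_w)$. So its cokernel has dimension at most $d-3$. But $R$ and $\cN$ have depth $d$, so a nonzero cokernel would have depth at least $d-1$. Hence it is zero.

\smallskip\noindent\textbf{Step 3.} \emph{The remaining assertions.}

Now $f_w$ is surjective, hence bijective. So $R_w$ is Cohen--Macaulay, and it is normal by Proposition \ref{R2}. Lemma \ref{determined} gives $\cM\simeq\cB_R^{\oplus r}$. Thus $\cB_R$ is exact, and $\cB_R(\pi_w)$ is the projection $R\to R_w$.

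By Lemma \ref{shap}(ii), $\cB_R(\Delta_w)$ is the kernel of the natural map $R_w\to\bigoplus_{s_\beta w\prec w}R_{s_\beta w}/\beta$. By Lemma \ref{boundary}(ii), the ring $R_{s_\beta w}/\beta$ is supported over $D_{w,\beta}$ and is generically reduced. It is Cohen--Macaulay, hence reduced. So the kernel is $J_w$.

The dual of $\pi_w$ embeds $\Delta_w$ in $\Xi$. The cokernel is $S$-free and does not involve $\Delta_w$ over $Q$. Hence $\cB_R(\Delta_w)$ is also the ideal of elements of $R$ killed by $\ker(R\to R_w)$. This is $\Hom_R(R_w,R)=\omega_{R_w}$. Finally $L(\lambda_w)$ is the image of $\Delta_w/\mm_S\to\nabla_w/\mm_S$, which gives the last formula.
\end{proof}

\section{A local model in arbitrary weight}\label{local}

We extend the local model of the trianguline variety to all generic points. We then express the regularity of $\psi$ along a divisor by analytic equations.

In this section $K/\Q_p$ is finite and split by $L$, and $X_\tri$ is the trianguline variety of an $n$-dimensional residual representation of $\cG_K$. Parameters are in the Galois normalization. We fix a point $x=(r,\delta)\in X_\tri(L)$ with $\delta$ generic, and put $h_{\tau,i}=\wt_\tau(\delta_i)$ for $\tau:K\hookrightarrow L$. The letter $A$ denotes a local artinian $L$-algebra with residue field $L$.

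\subsection{$\BdR$-representations}\label{bdr}

We reduce to the almost de Rham representations of \cite[\S\S3.1, 3.2]{BHS}.

Let $\mathsf W^+$ be an $A\otimes\BdR^+$-representation of $\cG_K$ whose Sen weights modulo $\mm_A$ lie in $L$, and put $\mathsf W=\mathsf W^+[1/t]$. By Fontaine \cite[\S3]{Fo}, $\mathsf W^+$ descends canonically to a $K_\infty[[t]]$-module $D^+_{\rm dif}$, where $K_\infty=K(\mu_{p^\infty})$. This module carries the infinitesimal action $\Theta$ of $\mathrm{Gal}(K_\infty/K)$. The operator $\Theta$ lifts the Sen operator and satisfies $\Theta t=t(\Theta+1)$.

Decompose the $\tau$-part of each $D^+_{\rm dif}/t^N$ according to the classes modulo $\Z$ of the generalized eigenvalues of $\Theta$. This gives functorial and exact decompositions
\[\mathsf W^+=\bigoplus_{\tau,\ c\in L/\Z}\mathsf W^+_{\tau,c},\qquad\mathsf W=\bigoplus_{\tau,\ c\in L/\Z}\mathsf W_{\tau,c}.\]
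The summands with $c\neq0$ have no Galois cohomology, by Tate and Sen. The others are almost de Rham. So $H^1(\cG_K,\mathsf W)$ is the cokernel of Fontaine's operator $\nu$ on $D_{\rm pdR}(\mathsf W)$ \cite[\S3.4]{BHS}. In particular this functor is right exact and commutes with base change in $A$.

For each $\tau$ and each class which contains some $h_{\tau,i}$, choose a representative $c=h_{\tau,i}$. Choose also a character $\chi_{\tau,c}$ of $\cG_K$ which agrees with $\delta_i$ on $\cO_K^\times$. Then $\mathsf W_{\tau,c}(\chi_{\tau,c}^{-1})$ is almost de Rham, and we put
\[D_{\tau,c}(\mathsf W):=D_{\rm pdR}\big(\mathsf W_{\tau,c}(\chi_{\tau,c}^{-1})\big).\]
Assume that only these classes occur in $\mathsf W$, and apply \cite[Lem.~3.1.4, Lem.~3.2.2]{BHS} to each summand. We find that $\mathsf W$ is equivalent to the data of the free $A$-modules $D_{\tau,c}(\mathsf W)$ with their nilpotent operators $\nu$. Its lattices correspond to $\nu$-stable filtrations $\Fil^\bullet$ with free graded pieces, and its flags to $\nu$-stable flags. The comparison of $D_{\rm pdR}$ with $D^+_{\rm dif}$ (\cite[\S\S3.6, 4.3]{Fo}, see the proof of \cite[Prop.~3.1.1]{BHS}) gives, for $N\geq1$,
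\begin{equation}\label{dif}
\big(\text{generalized $c$-eigenspace of }\Theta\text{ on }D^+_{{\rm dif},\tau}/t^N\big)\simeq K_\infty\otimes_K\big(\Fil^0D_{\tau,c}/\Fil^ND_{\tau,c}\big),
\end{equation}
where $\Theta$ corresponds to $c+\nu$.

\subsection{The local model}

Let $\cR$ be the Robba ring. By \cite[Prop.~3.7.1]{BHS}, $\cD:=D_{\rm rig}(r)[1/t]$ has a unique triangulation $\cD_\bullet$ of parameter $\delta$. By \cite[Prop.~3.4.6]{BHS}, the deformations of $r$ to which $\cD_\bullet$ lifts are represented by a quotient $R_{r,\cD_\bullet}$ of the framed deformation ring of $r$. By \cite[Prop.~3.7.3]{BHS}, $\widehat\cO_{X_\tri,x}$ is a quotient of $R_{r,\cD_\bullet}$, compatibly with the parameters. These three results assume only that $\delta$ is generic.

Put $G=\prod_{\tau,c}\GL(D_{\tau,c})$, where $D_{\tau,c}=D_{\tau,c}(\BdR\otimes r)$. The triangulation gives a full flag of $D_{\tau,c}$, indexed by the $i$ with $h_{\tau,i}\in c+\Z$. The Hodge filtration gives a partial flag, of type $P$ say. With $\psi=\nu$, and after a choice of bases, these data define $x_\dR\in X(L)$. Let $h$ be the rearrangement of $\wt(\delta)$ by $W$ which is increasing within each class. For $w\in\Wb$, let $\delta_w$ be the algebraic twist of $\delta$ of weight $w(h)$.

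\begin{theo}\label{model}
(i) The ring $R_{r,\cD_\bullet}$ has the same dimension as $X_\tri$. The power series ring over it which also parametrizes bases of the $D_{\tau,c}$ is formally smooth over $\widehat\cO_{X,x_\dR}$. The maps $\kappa$ and $\kappa'$ are defined over $R_{r,\cD_\bullet}$, and $\kappa=\wt(\delta_A)-\wt(\delta)$ on a deformation of parameter $\delta_A$.

(ii) Let $(r,\delta')\in X_\tri$ with $\delta'\delta^{-1}$ algebraic. Then $\delta'=\delta_w$ for some $w$ with $x_\dR\in X_w$. The completed local ring of $X_\tri$ at $(r,\delta')$ is the quotient of $R_{r,\cD_\bullet}$ defined by $X_w$.
\end{theo}

\begin{proof}
For integral weights this is due to \cite{BHS} and \cite[Th.~1.4]{Wu}, and we follow their method. The formula for $\kappa$ is \cite[Lem.~3.3.6]{BHS}, applied after twisting by $\chi_{\tau,c}^{-1}$. The maps $\kappa$ and $\kappa'$ do not depend on the bases.

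Let $\eta=\delta_j/\delta_i$ with $i\neq j$. We first show that
\begin{equation}\label{surj}
H^1_{\varphi,\Gamma}(\cR(\eta)[1/t])\longrightarrow H^1\big(\cG_K,W_\dR(\cR(\eta))\big)
\end{equation}
is surjective. Take $D=t^N\cR(\eta)$, with $N$ so large that the integral Sen weights of $D$ are positive. Then $H^1(\cG_K,W^+_\dR(D))=0$, and $H^2(D)=0$ by genericity. The cohomology of the associated B-pair \cite[\S\S2.1, 5]{Na} gives an exact sequence
\[H^1(\cG_K,W_e(D))\oplus H^1(\cG_K,W^+_\dR(D))\longrightarrow H^1(\cG_K,W_\dR(D))\longrightarrow H^2(D).\]
The category of $\mathrm B_e$-representations is equivalent to that of $(\varphi,\Gamma)$-modules over $\cR[1/t]$, by the proof of \cite[Prop.~3.5.1]{BHS}. So \eqref{surj} is onto.

Next we show that the passage from deformations of $(\cD,\cD_\bullet)$ to deformations of the flagged representation $W_\dR(\cD)$ is formally smooth. Let $A\to A'$ be surjective. Suppose given a deformation of the first kind over $A'$, and a lift to $A$ of its image. Since $\wt$ is smooth, we can lift the parameter to some $\delta_A$ with the prescribed $\kappa$. By \S\ref{bdr}, the graded pieces of the given lift are then the $W_\dR(\cR_A(\delta_{A,i}))$. We lift the triangulation one step at a time. With $M=\cD_{A,i-1}(\delta_{A,i}^{-1})$ and $M'=M\otimes_AA'$, the $i$-th step requires the surjectivity of
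\[H^1_{\varphi,\Gamma}(M)\longrightarrow H^1_{\varphi,\Gamma}(M')\times_{H^1(\cG_K,W_\dR(M'))}H^1(\cG_K,W_\dR(M)).\]
By genericity, $H^0_{\varphi,\Gamma}$ and $H^2_{\varphi,\Gamma}$ vanish on successive extensions of the $\cR(\eta)[1/t]$ \cite[Lem.~3.4.3(i)]{BHS}. So $H^1_{\varphi,\Gamma}$ is exact on them and commutes with base change. We saw in \S\ref{bdr} that $H^1(\cG_K,-)$ is right exact and commutes with base change. By d\'evissage from \eqref{surj}, the map $H^1_{\varphi,\Gamma}(M)\to H^1(\cG_K,W_\dR(M))$ is onto. The required surjectivity is now \cite[Lem.~3.4.5]{BHS}.

A deformation of $D_{\rm rig}(r)$ is the same as a deformation of $\cD$ together with a $\BdR^+$-lattice, by Berger's equivalence as in \cite[Prop.~3.5.1]{BHS}. Base change and \S\ref{bdr} then give the formal smoothness in (i).

For the dimension, rigidify the graded pieces of the triangulation. The resulting deformation functor of $(\cD,\cD_\bullet)$ is smooth of dimension $n+d_0$, where $d_0=[K:\Q_p]n(n+1)/2$. This is the count in the proof of \cite[Prop.~3.5.7]{BHS}, which uses only genericity. Forgetting the rigidification and adding bases gives dimension $d_0+\dim G$. The space of pairs $(F_\bullet,\psi)$ and the scheme $X$ both have dimension $\dim G$. Adding the framing of $r$ and removing the bases, we get $\dim R_{r,\cD_\bullet}=n^2+d_0=\dim X_\tri$.

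For (ii), the triangulation attached to $(r,\delta')$ is again $\cD_\bullet$. As $X_\tri$ is reduced and equidimensional, its completion at $(r,\delta')$ is a union of components of $\Spec R_{r,\cD_\bullet}$. On an $A$-point of this completion, the $\tau$-Sen polynomial is $\prod_i(T-\wt_\tau\delta'_{A,i})$ \cite[Lem.~3.7.6]{BHS}. It is also the product of the characteristic polynomials of $c-j+\nu$ on the graded pieces $\mathrm{gr}^jD_{\tau,c}$ \cite[Lem.~3.7.5]{BHS}. Modulo $\mm_A$ this shows that $\delta'=\delta_w$ for some $w$. Factorizations into coprime factors lift uniquely to $A$, so $(\kappa,\kappa')$ factors through $\cT_w$. By (X1) and (X3), only the component defined by $X_w$ can have this property.
\end{proof}

\subsection{The semisimple locus}

Fix $\tau$, indices $a\neq b$ and an integer $k\geq1$. We now view the $h_{\tau',i}$ as functions on $X_\tri$. Let $H\subset X_\tri$ be the subspace $h_{\tau,a}-h_{\tau,b}=k$.

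\begin{lem}\label{ss}
There is a closed analytic subspace $H^\sss\subset H$ with the following properties.
\begin{enumerate}
\item[(i)] It contains every point of $H$ at which the Galois representation is de Rham.
\item[(ii)] Let $x\in H(L)$ be generic. Let $\widehat\cO_{H,x}\to C$ be a local homomorphism to a complete noetherian local domain with residue field $L$. Assume that the differences $h_{\tau',i}-h_{\tau',j}$, $i\neq j$, are nonconstant in $C$, except for $\pm(h_{\tau,a}-h_{\tau,b})$. Then the ideal of $H^\sss$ vanishes in $C$ if and only if $\psi$ is not regular over the fraction field of $C$.
\end{enumerate}
\end{lem}

\begin{proof}
The module $D^+_{{\rm dif},\tau}/t^{k+1}$ exists in families \cite[\S4]{BC}. Over an affinoid $U$ it is defined over $\cO(U)\otimes_{\tau,K}K(\mu_{p^s})$ for $s$ large, it is finite projective, and it commutes with base change. The characteristic polynomial of $\Theta$ on it is
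\[\chi(T)=\prod_{j=1}^n\prod_{i=0}^k(T-h_{\tau,j}-i).\]
On $H$ the root $h_{\tau,a}=h_{\tau,b}+k$ occurs twice. Put $\chi_0(T)=\chi(T)/(T-h_{\tau,a})$, and define $H^\sss$ by $\chi_0(\Theta)=0$. At a de Rham point $\Theta$ is semisimple and its eigenvalues are roots of $\chi_0$. This proves (i).

For (ii), we may take $c=h_{\tau,a}(x)$ as the representative of its class. Over an artinian quotient of $C$, the operator $\Theta-h_{\tau,a}$ is invertible on all generalized eigenspaces but that of $c$. On those, $\chi_0(\Theta)=0$ by Cayley--Hamilton. Apply \eqref{dif} to all artinian quotients. We find that $\chi_0(\Theta)=0$ over $C$ if and only if $\chi_0(c+\nu)=0$ on $\Fil^0D_{\tau,c}/\Fil^{k+1}D_{\tau,c}$.

Now pass to the fraction field. The eigenvalues of $\psi$ on a factor $D_{\tau',c'}$ are the $h_{\tau',j}-h_{\tau',j}(x)$. They are distinct, except for one double eigenvalue on $D_{\tau,c}$, given by $j=a$ and $j=b$. It occurs in $\mathrm{gr}^0$ and in $\mathrm{gr}^k$. So the corresponding generalized eigenplane is a subquotient of $\Fil^0/\Fil^{k+1}$. Moreover $h_{\tau,a}$ is a simple root of $\chi_0$. Hence $\chi_0(c+\nu)=0$ if and only if $\nu$ is scalar on this plane, that is, if and only if $\psi$ is not regular.
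\end{proof}

\section{The patching functor}\label{patch}

We construct the patching functor at a generic point and prove that it satisfies the hypotheses of Theorem \ref{rigid}.

\subsection{Construction}\label{construction}

The assumptions (a)--(c) of the introduction provide rings $S_\infty\to R_\infty$ and a patched Banach representation $\Pi_\infty$ of $G_p$ \cite{CEG}, \cite[\S3.2]{BHS1}. Let $\Pi_\infty^\an$ be its space of $R_\infty$-analytic vectors. Write $\fX_\infty=(\Spf R_\infty)^{\rm rig}=\fX_{\rhobar_p}\times\fX'$, where $\fX'$ is the product of a polydisc and of the deformation spaces away from $p$. The patched eigenvariety $X_p\subset\fX_\infty\times\widehat T_p$ is the support of the coherent sheaf $\cM_\infty=J_{B_p}(\Pi_\infty^\an)^\vee$. Put $\cW_\infty=(\Spf S_\infty)^{\rm rig}\times\widehat T_p^0$, where $T_p^0\subset T_p$ is the maximal compact subgroup, and $d=\dim\cW_\infty$. We use the following facts.

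\begin{enumerate}
\item[(P1)] $X_p$ is a union of irreducible components of $\iota(\prod_\pp X_\tri(\rhobar_\pp))\times\fX'$, a space of pure dimension $d$ \cite[\S3.6]{BHS1}.
\item[(P2)] $X_p$ is finite over a Fredholm hypersurface in $\cW_\infty\times\mathbb G_m$. It is covered by affinoids which are finite over affinoids of $\cW_\infty$, over which the sections of $\cM_\infty$ are finite projective \cite[\S3.3]{BHS1}, \cite[Lem.~3.8 and its proof]{BHS2}.
\item[(P3)] For every maximal ideal $\af$ of $S_\infty[1/p]$, the dual of $\Pi_\infty[\af]$ is finite projective over the Iwasawa algebra of a maximal compact subgroup of $G_p$, with $p$ inverted. For the augmentation ideal, $\Pi_\infty^\an[\af]=\Pi$ \cite[\S3.2]{BHS1}.
\item[(P4)] If $y\in\fX_\infty$ and $\Pi_\infty[\mm_y]$ has nonzero locally algebraic vectors, then $y$ is de Rham above $p$. This is \cite[\S4]{CEG}, applied at all the places above $p$.
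\end{enumerate}

Fix any generic point $x=(y,\delta)\in X_p(L)$. Define $\lambda$, $G$, $P$, $\delta_w$ and $x_w=(y,\delta_w)$ as in the introduction, and write $\delta_1$, $x_1$ for the trivial coset. The weight of $\delta^\natural$ is $\mu+\varrho$ up to a central shift. So this notation agrees with \S\ref{local}, taken at all $\pp$ at once, and we get $x_\dR$ and $w_x$.

Let $R_p$ be the completed tensor product of the rings of Theorem \ref{model}, and $R_{p,w}$ its quotient defined by $X_w$. Let $R^p$ be the completed local ring of $\fX'$ at $y$. Put $R'=R_p\widehat\otimes R^p$ and $R'_w=R_{p,w}\widehat\otimes R^p$. The ring $R'$ has dimension $d$ and is a quotient of the completed local ring $\Omega$ of $\fX_\infty\times\widehat T_p$ at $x_1$. By twisting, $\Omega$ is also the completed local ring at each $x_w$.

The following construction is that of \cite[\S5.2]{BHS} and \cite{HHS}, written for an arbitrary weight. Let $E\in\Ot$ be killed by a power of $\mm_S$. Let $N_p$ act on $E$ by exponentiation, and let $T_p$ act on $E_\nu$ by $z^{\nu-\lambda}$. Then $B_p$ acts by conjugation on $\Hom_\lieg(E,\Pi_\infty^\an)$. The action of $N_p$ is smooth, and $h\in\liet$ acts by $\lambda(h)+h\in S$. Fix a compact open subgroup $N_0\subset N_p$. The monoid $T_p^+$ contracting $N_0$ acts on the $N_0$-invariants by Hecke operators. Let $\mathcal H(E)$ be the generalized $x_1$-eigenspace of $R_\infty$ and $T_p^+$ in $\Hom_\lieg(E,\Pi_\infty^\an)^{N_0}$, and let $\cM(E)$ be its dual, an $\Omega$-module. For any $E\in\Ot$, put $\cM(E)=\varprojlim_j\cM(E/\mm_S^jE)$.

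\begin{prop}\label{exact}
The functor $\cM$ is exact and $S$-linear, with values in finite $R'$-modules. It sends $S$-free objects to MCM modules. The module $\cM(\Delta_w)$ is the completed stalk of $\cM_\infty$ at $x_w$, and it is an $R'_w$-module.
\end{prop}

\begin{proof}
Evaluate at the highest weight vector and use \cite[\S3.2]{Em}. This identifies $\mathcal H(\Delta_w/\mm_S^j)$ with the part of the generalized $x_w$-eigenspace of $J_{B_p}(\Pi_\infty^\an)$ killed by $\mm_S^j$. So $\cM(\Delta_w)$ is the completed stalk. It is an $R'_w$-module by (P1) and Theorem \ref{model}(ii). By (P2) it is finite free over the completed local ring $\Lambda=\widehat S_\infty\widehat\otimes S$ of $\cW_\infty$.

As $\mathcal H$ is left exact, $\cM$ is right exact on objects of finite length. It sends them to finite $\Lambda$-modules, by d\'evissage to quotients of Verma modules. Passing to the limit, $\cM$ is right exact on $\Ot$, with values in finite $\Lambda$-modules. So $\cM=\mathsf Q\otimes_\cA-$, where $\mathsf Q=\cM(\cA)$.

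We claim that $\cM(E)$ is $\Lambda$-free if $E$ has a Verma flag. Write $0\to E'\to E\to\Delta_w\to0$, where $\cM(E')$ is free by induction. The sequence splits over $Q$, so the kernel of $\cM(E')\to\cM(E)$ is $S$-torsion, hence zero. This proves the claim. In particular $\mathsf Q$ is $\Lambda$-free. It embeds in a sum of modules $\cM(\Delta_w)\otimes Q$, so it is an $R'$-module, and so is every $\cM(E)$.

Let $\af\subset S_\infty[1/p]$ be the maximal ideal below $y$. The functor $E\mapsto\mathcal H(E)[\af]$ is exact on $\cO_\lambda$. Indeed, by (P3) and \cite[Lem.~5.2.5]{BHS}, $\Hom_\lieg(-,\Pi_\infty^\an[\af])$ is exact on finitely generated $U(\lieg)$-modules. Taking $N_0$-invariants is exact. Passing to generalized eigenspaces preserves exactness, by the proof of \cite[Lem.~5.2.6]{BHS}. That proof uses only that, on the $N_0$-invariants of a fixed weight, some element of $T_p^+$ acts as an inductive limit of compact operators. This holds in every weight \cite[\S4.2]{Em}.

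It follows that $\mathsf Q/\mm_\Lambda\mathsf Q$ is projective over $\cA/\mm_S\cA$. Lift it to a projective module over $\cA\otimes_S\Lambda$, and lift the identity to a map from this module to $\mathsf Q$. Both are $\Lambda$-free, so this map is bijective. Hence $\cM$ is a direct summand of a finite sum of copies of $\Lambda\otimes_S-$. It is therefore exact, and sends $S$-free objects to $\Lambda$-free modules. These have depth $d$.
\end{proof}

\subsection{Constancy of the rank}

Choose a system of parameters $z_1,\dots,z_e$ of $R^p$. Then $R'$ is finite over $R:=R_p[[z_1,\dots,z_e]]$. For $w\succeq w_x$, let $r_w$ be the rank of $\cM(\Delta_w)$ over the domain $R_w:=R_{p,w}[[z_1,\dots,z_e]]$. Adjoining the variables for the bases in Theorem \ref{model}(i) changes neither minimal primes nor ranks nor generic lengths. So we may argue as if $R$ were a power series ring over $\widehat\cO_{X,x_\dR}$.

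\begin{prop}\label{rank}
At every generic point $x$ of $X_p$, the rank $r_w$ is independent of $w\succeq w_x$.
\end{prop}

Fix a positive root $\beta$ of $\lieg$ and an integer $k\geq1$. Let $H\subset X_p$ and $\cW_H\subset\cW_\infty$ be the subspaces where $\langle\wt+\varrho,\beta^\vee\rangle=k$. By (P2), $H$ has pure dimension $d-1$. Pull back the subspace of Lemma \ref{ss} to $H^\sss\subset H$.

Let $\phi\in\Pi_\infty^\an$ be killed by $\Lie N_p$ and by the equation of this hyperplane. Then $\theta_{\beta,k}\phi$ is again killed by $\Lie N_p$. We also have $(\Ad(g)\theta_{\beta,k})\phi=\theta_{\beta,k}\phi$ for $g\in N_p$. Both facts hold in the universal Verma module over the hyperplane, of which $U(\lieg)\phi$ is a quotient. So on such vectors $\theta_{\beta,k}$ commutes with $N_p$, and with the Hecke operators up to the twist $z^{-k\beta}$. It is continuous and $R_\infty$-linear. It thus induces a map on Jacquet modules, whose dual is a morphism from a twist of $\cM_\infty$ to $\cM_\infty|_H$. Let $\cQ$ be the cokernel, a coherent sheaf on $H$. Its fibre at a point is dual to the space of eigenvectors killed by $\theta_{\beta,k}$.

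Call an irreducible component $\cZ$ of $H$ \emph{defective} if it contains a generic point, lies in the support of $\cQ$, and does not lie in $H^\sss$.

\begin{lem}\label{dictionary}
Let $x\in X_p$ be generic, and $w\in\Wb$ with $\langle\lambda_w+\varrho,\beta^\vee\rangle=k$. Put $v=s_\beta w$. If $v\succeq w_x$, then $r_v\leq r_w$. A defective component passes through $x_w$ if and only if $v\succeq w_x$ and $r_v<r_w$.
\end{lem}

\begin{proof}
Let $\widehat\cQ$ be the completed stalk of $\cQ$ at $x_w$. Lemma \ref{shap}(i) and Proposition \ref{exact} give an exact sequence
\[0\longrightarrow\cM(\Delta_v)/\beta\longrightarrow\cM(\Delta_w)/\beta\longrightarrow\widehat\cQ\longrightarrow0.\]
Consider the primes $\eta$ of $R_w$ which are minimal over $\beta$ and at which $\psi$ is regular. They are those above the generic point of $D_{w,\beta}$. By Lemma \ref{boundary}, they exist if and only if $v\succeq w_x$. At such a prime, $\beta$ is a uniformizer of both $R_w$ and $R_v$. So $\widehat\cQ_\eta$ has length $r_w-r_v$, and $r_v\leq r_w$.

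As $R'$ is finite over $R$, the condition ``$v\succeq w_x$ and $r_v<r_w$'' is thus equivalent to the following: the support of $\widehat\cQ$ in $\Spec R'$ has a component of dimension $d-1$ on which $\psi$ is generically regular. The components of dimension $d-1$ are the formal branches at $x_w$ of the components of $H$ lying in the support of $\cQ$. Such a branch is finite and surjective over $\Spec\Lambda/\beta$. So the weights satisfy no relation on it other than $\beta=0$, and Lemma \ref{ss}(ii) applies. It shows that $\psi$ is generically regular on the branch if and only if the corresponding component of $H$ is not in $H^\sss$.
\end{proof}

\begin{lem}\label{dense}
Let $\cZ$ be an irreducible component of $H$ containing a generic point. There is an affinoid $U\subset X_p$ such that the generic points of $\cZ\cap U$ of integral weight $\mu$ are Zariski dense in $\cZ$. If $\beta$ is simple, this remains true when we require $\langle\mu+\varrho,\alpha^\vee\rangle>C$ for all simple roots $\alpha\neq\beta$, for any given $C$.
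\end{lem}

\begin{proof}
The space $\cW_H$ is smooth. By (P2) and dimensions, $\cZ$ maps onto an irreducible component of a Fredholm hypersurface over $\cW_H$. Such a component is itself a Fredholm hypersurface over a connected component $\cW'$ of $\cW_H$ \cite[\S4]{Co}. So the image of $\cZ$ is Zariski open and nonempty in $\cW'$.

Over any closed polydisc, the logarithm $\wt:\widehat T^0_p\to\liet^*$ is a disjoint union of finite \'etale covers. Hence $\cW'$ maps onto the hyperplane, and contains a point of integral weight. Twist such a point by algebraic characters $z^\nu$ close to $1$ with $\langle\nu,\beta^\vee\rangle=0$. The resulting weights are Zariski dense in every small neighbourhood. This stays true if $\nu$ is restricted to a translate of a nonempty open real cone. So points of integral weight are Zariski dense in $\cW'$, and $\cZ$ contains one.

Take an affinoid $U$ around this point as in (P2). An irreducible component of $\cZ\cap U$ through the point is finite and surjective over a connected affinoid of $\cW'$. Hence the points of $\cZ\cap U$ with integral weight in a prescribed translated cone are Zariski dense in $\cZ$. This allows the inequalities of the statement.

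It remains to ensure genericity. Suppose that $\delta^\natural_{\pp,i}/\delta^\natural_{\pp,j}$ is algebraic, or $\varepsilon$ times algebraic. Then the valuation of its value at $p$ is $\sum_\tau(h_{\tau,i}-h_{\tau,j})$, up to a bounded error. This valuation is bounded on $U$. We can choose the translated cone so that all these sums are large in absolute value. The only exception is the sum which is constant on $H$, when $F^+_\pp=\Q_p$ and $\beta$ is the root $\pm(e_i-e_j)$ at $\pp$. For that pair, nongenericity means that the ratio is one of finitely many characters. This is a Zariski closed condition, and it does not hold on all of $\cZ$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{rank}]\

\smallskip\noindent\textbf{Step 1.} \emph{There is no defective component when $\beta$ is simple.}

Let $\cZ$ be one. Take a point $(y,\delta)\in\cZ\cap U$ as in Lemma \ref{dense}, of weight $\mu$, and put $k_\alpha=\langle\mu+\varrho,\alpha^\vee\rangle$. Let $f_\alpha$ be the root vector of $-\alpha$, so that $\theta_{\beta,k}=f_\beta^k$. As the point is in the support of $\cQ$, there is an eigenvector $\phi\neq0$ with $f_\beta^k\phi=0$.

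For a simple root $\alpha\neq\beta$, the vector $f_\alpha^{k_\alpha}\phi$ is an eigenvector for $\delta z^{-k_\alpha\alpha}$. Let $\mathsf t\in T_p^+$ contract $N_p$ strictly. Since $\Pi_\infty$ is unitary, the eigenvalues of $\mathsf t$ on the Jacquet module are bounded \cite[Lem.~4.4.2]{Em}. But $|\delta(\mathsf t)|$ is bounded below on $U$, and $|\alpha(\mathsf t)|<1$. So $f_\alpha^{k_\alpha}\phi=0$ if $C$ is large. Then $U(\lieg)\phi$ is finite dimensional, and $\phi$ is locally algebraic. By (P4), $y$ is de Rham above $p$. Such points are Zariski dense in $\cZ$, so $\cZ\subset H^\sss$ by Lemma \ref{ss}(i). This is a contradiction.

\smallskip\noindent\textbf{Step 2.} \emph{The proposition holds if $x$ has integral weight.}

In this case every root of $\lieg$ is a root of $G$. If $v\succeq w_x$ is not the maximal element of $\Wb$, there is a simple root $\alpha$ with $s_\alpha v\succ v$. By Step 1 and Lemma \ref{dictionary}, $r_v=r_{s_\alpha v}$. So every $r_v$ equals the rank at the maximal element.

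\smallskip\noindent\textbf{Step 3.} \emph{There is no defective component for any $\beta$.}

By Lemma \ref{dense}, a defective component would contain a generic point of integral weight. At this point, Lemma \ref{dictionary} would give two different ranks. This contradicts Step 2.

\smallskip\noindent\textbf{Step 4.} Now let $x$ be arbitrary. By Step 3 and Lemma \ref{dictionary}, $r_v=r_{s_\beta v}$ whenever $w_x\preceq v\prec s_\beta v$, for $\beta$ a positive root of $G$. These relations generate the Bruhat order.
\end{proof}

\section{Global applications}

We compute the patching functor and deduce the theorems of the introduction.

\subsection{The main theorem}

We keep the notation of \S\ref{construction}.

\begin{theo}\label{main}
Let $x$ be any generic point of $X_p$. Then $\cN:=\cM(\Xi)$ is nonzero and flat over $R_p$, and there is an isomorphism of functors from $\Ot$ to $R'$-modules
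\[\cM\simeq\cB_{R_p}\otimes_{R_p}\cN.\]
If $R^p$ is regular, then $\cN$ is free over $R'$.
\end{theo}

\begin{proof}
Let $R^\square$ be obtained from $R$ by adjoining the variables for the bases. It is a power series ring over $\widehat\cO_{X,x_\dR}$, by Theorem \ref{model}. By Propositions \ref{exact} and \ref{rank}, the functor $\cM\otimes_RR^\square$ satisfies the hypotheses of Theorem \ref{rigid}. The common rank is positive because $x\in X_p$. So $\cN$ is nonzero and free over $R$, and $Z$ acts on it through $R_p$. Now apply Lemma \ref{determined}. If $R^p$ is regular, we can choose the $z_i$ so that $R=R'$.
\end{proof}

\subsection{Companion forms}

Let $x\in Y(U^p,\rhobar)\subset X_p$ be generic.

\begin{proof}[Proof of Theorem \ref{A}]
By (P3), $S^\dagger(x_w)$ is dual to $\cM(\Delta_w)\otimes_{R'}L$, and $S^\dagger(L(\lambda_w))$ is dual to $\cM(L(\lambda_w))\otimes_{R'}L$. Theorem \ref{main} gives
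\[\cM(E)\otimes_{R'}L\simeq\big(\cB_{R_p}(E)\otimes_{R_p}L\big)\otimes_L\big(\cN\otimes_{R'}L\big).\]
The first factor can be computed after the flat base change to $R^\square$, where Theorem \ref{rigid} applies. For $E=\Delta_w$, its dimension is the Cohen--Macaulay type of $X_w$ at $x_\dR$ if $w\succeq w_x$, and is zero otherwise. For $E=L(\lambda_w)$, it is the number of generators in (iii). As $X_{w_x}$ is smooth at $x_\dR$, we get $\dim\cN\otimes_{R'}L=m$, and this is positive. This proves (ii) and (iii), and shows that $x_w\in Y(U^p,\rhobar)$ if and only if $w\succeq w_x$. By Theorem \ref{model}(ii), every companion point is of the form $x_w$.
\end{proof}

The next corollary makes (iii) more concrete. It applies in particular when $\rho$ is de Rham above $p$.

\begin{cor}
Assume that $\psi=0$ at $x_\dR$. Then $S^\dagger(L(\lambda_w))\neq0$ if and only if $w\succeq w_x$. If moreover $P=B$ and $w\succeq w_x$, its dimension is at least $m$ times the Cohen--Macaulay type of $\overline{BwB}/B$ at $w_xB$.
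\end{cor}

\begin{proof}
The locus $\psi=0$ in $X_w$ is the closure $C_w$ of the $G$-orbit of $(B,wP)$, and it lies in $X_w\times_\liet\{0\}$. The projection $X_w\to C_w$ and the inclusion $C_w\to X_w$ both preserve boundaries. So $J_w$ maps onto the radical ideal of the boundary of $C_w$, which is nonzero at every point. If $P=B$, this ideal is locally isomorphic to the dualizing sheaf \cite[\S2.2]{Bri}. Finally $C_w$ is locally the product of a smooth variety and the Schubert variety.
\end{proof}

\subsection{The sheaf of overconvergent forms}

We end with the local structure of the eigenvariety.

\begin{proof}[Proof of Theorem \ref{B}]
Write $x=x_w$. The ring $R^p$ is regular by assumption. By Theorems \ref{main} and \ref{rigid}, $R'_w$ is Cohen--Macaulay and $\cM(\Delta_w)\simeq\omega_{R'_w}^{\oplus m}$. This module is faithful over $R'_w$ and finite over $\Lambda$. So $R'_w$ is finite over the regular ring $\Lambda$, of the same dimension, and is therefore free over it.

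Let $\af$ be the augmentation ideal of $S_\infty[1/p]$. It is generated by a regular sequence on $R'_w$. So $R'_w/\af$ is Cohen--Macaulay and free over $S$. By (P3), the completed stalk of $J_{B_p}(\Pi)^\vee$ at $x$ is
\[\cM(\Delta_w)/\af\simeq\omega_{R'_w/\af}^{\oplus m},\]
a faithful $R'_w/\af$-module. Since $Y(U^p,\rhobar)$ is the schematic support of this sheaf, its completed local ring at $x$ is $R'_w/\af$. All the assertions follow.
\end{proof}

\begin{rem}
{\rm Under the assumptions of Theorem \ref{B}, the completed local ring of $Y(U^p,\rhobar)$ at $x=x_w$ is thus a quotient of $R'_w$ by a regular sequence. So the eigenvariety is Gorenstein at $x$ if and only if $X_w$ is Gorenstein at $x_\dR$, and it is singular at $x$ whenever $X_w$ is singular at $x_\dR$.}
\end{rem}

\end{document}
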